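\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{rmk}[lemma]{Remark}
\newtheorem*{mainappl}{Main application}

\def\mes{\operatorname{mes}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\rank{\operatorname{rank}}
\def\capa{\operatorname{cap}}
\def\E{\mathbb E}
\def\HS{\mathrm{HS}}

\begin{document}

\title{A converse to Guarneri's bound in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the work of Guarneri, Combes, and Last, a wave packet with a thick spectral measure has to spread quickly, while well-known examples rule out the na\"ive converse. We show that a converse does hold for all ergodic operators with exponentially decaying hopping, in arbitrary dimension: the expected distance travelled up to time $t$ is bounded by an explicit functional of the spectral measure at resolution $1/t$. In particular, the growth exponent of the first moment is almost surely at most the box-counting dimension of the spectrum. Nothing is assumed about the coupling, the base dynamics, or the decay of the Green function, and no time average is taken.

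For operators of finite range we also find, up to constant factors, the largest time-averaged moment of each order $p \geq 1$ that is compatible with a given spectrum at resolution $1/t$. The answer is a potential-theoretic quantity which does not depend on the dimension. The moments of order $p<1$ are bounded by the multifractal sums of the density of states.
\end{abstract}

\section{Introduction}

\paragraph{Background} Let $(\Theta, \mathbb P)$ be a probability space with a measure-preserving action $T$ of $\mathbb Z^\nu$, and let $H = (H_\theta)$ be a measurable family of self-adjoint operators on $\ell_2(\mathbb Z^\nu)$ with uniformly bounded norms. We call $H$ \emph{stationary} if
\begin{equation}\label{eq:cov}
H_{T^v\theta}(x,y) = e^{i(\phi(x) - \phi(y))} H_\theta(x+v, y+v)
\end{equation}
for some real functions $\phi = \phi_{v,\theta}$, and \emph{ergodic} if in addition $T$ is ergodic. The phase factor makes room for magnetic fields. Our standing assumption is that, for some non-random $A$ and $\varsigma > 0$,
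\begin{equation}\label{eq:assum}
|H_\theta(x,y)| \leq A(x-y) \quad (x \neq y)~, \qquad \sum_{w \neq 0} A(w) e^{\varsigma \|w\|} < \infty~,
\end{equation}
where $\|w\| = \max_j |w_j|$. Random and almost periodic Schr\"odinger operators belong to this class, as do their long-range versions. We say that $H$ has \emph{range} $R \in \mathbb N$ if $H(x,y) = 0$ for $\|x-y\| > R$. The letters $C, c$ stand for positive constants which depend only on $\nu$, unless we indicate otherwise; the constants implicit in $\lesssim$ and $\gtrsim$ may depend on the operator, but not on time.

The spreading of a particle released at the origin is described by
\[ P_t(w) = |e^{itH}(0,w)|^2~, \quad M_p(t) = \sum_{w} P_t(w) \|w\|^p~, \quad \langle M_p \rangle_t = \frac2t \int_0^\infty e^{-2s/t} M_p(s)\, ds~. \]
We use $\langle \cdot \rangle_t$ for other time averages as well, and write $P_t(\|w\| > L)$ for $\sum_{\|w\| > L} P_t(w)$. Under (\ref{eq:assum}), $P_t(w)$ is exponentially small in $\|w\|$ once $\|w\|/t$ is large enough; we refer to this as the ballistic bound.

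Let $\mu$ be the spectral measure of $H$ at $\delta_0$. The inequality of Guarneri \cite{Gua}, Combes \cite{Com}, and Last \cite{Last} states that $\langle M_p \rangle_t \geq t^{pD/\nu - o(1)}$, where $D$ is the Hausdorff dimension of $\mu$. It was extended to the packing dimension by Guarneri and Schulz-Baldes \cite{GSB1}. Barbaroux, Germinet, and Tcheremchantsev \cite{BGT} strengthened it further, replacing $D$ with a generalised dimension which measures the growth of $\sum_I \mu(I)^q$; here $0<q<1$, and $I$ runs over a grid of intervals of length $1/t$.

Much less is known in the opposite direction. Simon \cite{Sim} showed that pure point spectrum implies $M_2(t) = o(t^2)$. However, the examples of Last \cite{Last} and del Rio--Jitomirskaya--Last--Simon \cite{DJLS} show that neither vanishing Hausdorff dimension of $\mu$ nor pure point spectrum gives a gain of a power of $t$. Upper bounds have therefore been sought in information other than the spectrum. For $\nu = 1$, Killip--Kiselev--Last \cite{KKL} and Damanik--Tcheremchantsev \cite{DT} use the growth of solutions and of transfer matrices; see \cite{JL,JP,LW} for later developments. In arbitrary dimension, Shamis and Sodin \cite{SS} and Liu \cite{Liu} use the decay of finite-volume Green functions. The method of \cite{SS} yields power-logarithmic bounds for quasiperiodic operators at large coupling, and the thinness of the spectral measures is then deduced from the dynamical bound by Guarneri's inequality.

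Our starting point is the question whether this last implication can be reversed: does a thin spectrum, by itself, force slow transport? (Operators with thin spectra are surveyed in \cite{DF}.) There is evidence for this in special one-dimensional models. Pi\'echon \cite{Pie} and Mantica \cite{Man} proposed, for the Fibonacci and Harper models and for Jacobi matrices attached to Julia sets, that the exponent of the $p$-th moment is the generalised dimension of order $1-p$ of the density of states. Rigorous upper bounds for Jacobi matrices with self-similar spectral measures were proved by Guarneri and Schulz-Baldes \cite{GSB2} and by Barbaroux and Schulz-Baldes \cite{BSB}. We do not know of an earlier power-law bound in terms of spectral data alone which applies to general ergodic operators.

\medskip\noindent
We prove that such bounds hold for every stationary operator, in every dimension. The mechanism is in the spirit of the Landauer picture of conduction. During a time $t$, a site on the boundary of a box can let through roughly one particle for each energy window of length $1/t$ in which it has appreciable spectral weight. If there are $N$ such windows, then of the $L^\nu$ states in a box of side $L$ only about $N L^{\nu-1}$ can leave, so a typical particle does not travel much further than $N$. Stationarity is what makes the origin a typical site.

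Let $N(\Sigma, \delta)$ be the least number of intervals of length $\delta$ covering a compact set $\Sigma$. The box-counting dimensions $\dim_B^+ \Sigma$ and $\dim_B^- \Sigma$ are the upper and the lower limit of $\log N(\Sigma, 1/t)/\log t$ as $t \to \infty$.

\begin{mainappl}[from Corollary~\ref{cor:exp} and Proposition~\ref{prop:exact}]
Let $H$ be an ergodic operator on $\ell_2(\mathbb Z^\nu)$ with spectrum $\Sigma$. Then
\[ \limsup_{t \to \infty} \frac{\log M_1(t)}{\log t} \leq \dim_B^+ \Sigma \quad \text{almost surely,} \qquad \limsup_{t \to \infty} \frac{\log \E M_1(t)}{\log t} \leq \dim_B^+ \Sigma~. \]
Every infinite compact set $\Sigma \subset \mathbb R$ is the spectrum of an ergodic operator of range $1$ for which the second inequality is an equality.
\end{mainappl}

Section~\ref{s:appl} contains this and other applications. In Section~\ref{s:opt} we show that the bounds are optimal. The upper bounds themselves are proved in Section~\ref{s:proof}.

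\paragraph{The main results} Let $\mathcal I_t$ be the collection of \emph{windows} $[j/t, (j+1)/t)$, $j \in \mathbb Z$, and let $h_k = \sum_{\|w\| \geq k} A(w)$. The first theorem involves only the spectral measure of the initial state.

\begin{thm}\label{thm:mu} Let $H$ be a stationary operator satisfying (\ref{eq:assum}). Then for every $t > 0$
\begin{equation}\label{eq:mu}
\E \max_{0 \leq s \leq t} M_1(s) \leq 48 \nu \sum_{k \geq 1} \E \sum_{I \in \mathcal I_t} \log \big(1 + h_k t \mu(I)\big)~.
\end{equation}
Consequently, for $0 < q \leq 1$ and $C_q = 48 \nu q^{-1} \sum_{k} h_k^q$,
\begin{equation}\label{eq:muq}
\E \max_{0 \leq s \leq t} M_1(s) \leq C_q \, t^q \, \E \sum_{I \in \mathcal I_t} \mu(I)^q~.
\end{equation}
\end{thm}

Thus the sums which bound the transport from below in \cite{BGT} also bound it from above.

The second theorem describes what the spectrum, as a set, says about the moments of order $p \geq 1$. For a non-empty compact $\Sigma \subset \mathbb R$, let $\Sigma_t = \{ E \in \mathbb R : \dist(E, \Sigma) \leq 1/t\}$. This is a finite union of disjoint intervals, each of length at least $2/t$. Let $\omega_t$ be its equilibrium measure, and let
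\begin{equation}\label{eq:green}
g_t(z) = \int \log|z - x| \, d\omega_t(x) - \log \capa \Sigma_t
\end{equation}
be the Green function of its complement with pole at infinity. It is continuous on $\mathbb C$, vanishes on $\Sigma_t$, and is positive and harmonic elsewhere (see \cite{Ran}). Set
\[ \gamma_t(E) = g_t(E + i/t)~, \qquad S_p(\Sigma, t) = t \int_{\Sigma_t} \gamma_t(E)^{1-p} \, dE~. \]
In particular, $S_1(\Sigma, t) = t \mes \Sigma_t \leq 3 N(\Sigma, 1/t)$.

\begin{thm}\label{thm:set} For every $p \geq 1$ there exist $C_p, c_p > 0$, depending only on $p$ and $\nu$, such that the following holds for every non-empty compact $\Sigma \subset \mathbb R$ and every $t > 0$.
\begin{enumerate}
\item If $H$ is a stationary operator of range $R$ with spectrum contained in $\Sigma_t$, then
\[ \E M_p(t) + \E \langle M_p \rangle_t \leq C_p R^p S_p(\Sigma, t)~. \]
\item There exists an ergodic operator of range $1$ with spectrum $\Sigma_t$ for which
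\[ \E \langle M_p \rangle_t \geq c_p S_p(\Sigma, t)~. \]
\end{enumerate}
\end{thm}

The third theorem concerns the bulk of the wave packet and the moments of order $p < 1$. These are controlled by the density of states $\rho = \E \mu$.

\begin{thm}\label{thm:dos} Let $H$ be a stationary operator of range $R$. Then for $t, L > 0$ and $0 < p < 1$
\begin{equation}\label{eq:dos}
\E P_t(\|w\| > L) \leq C \sum_{I \in \mathcal I_t} \min\Big(\rho(I), \frac RL\Big)~, \qquad \E M_p(t) \leq \frac{C R^p}{1-p} \sum_{I \in \mathcal I_t} \rho(I)^{1-p}~.
\end{equation}
\end{thm}

\begin{rmk}\label{rmk:main} We comment on the form and on the scope of these statements.
\begin{enumerate}
\item The last sum in (\ref{eq:dos}) is the one appearing in the relation of Pi\'echon and Mantica. The quantity $S_p$ is its counterpart for the equilibrium measure: by (\ref{eq:green}), for $E \in \Sigma_t$,
\begin{equation}\label{eq:gamma}
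\gamma_t(E) = \frac12 \int \log\Big(1 + \frac{1}{t^2(x-E)^2}\Big) d\omega_t(x) \geq \frac{\log 2}{2}\, \omega_t\big([E - 1/t, E + 1/t]\big)~.
\end{equation}
\item If $H$ is stationary with spectrum in $\Sigma$ and only satisfies (\ref{eq:assum}), then $\E M_p(t) \lesssim 1 + S_p(\Sigma, t) \log^p t$ for $t \geq 2$ and $p \geq 1$. Indeed, truncating the kernel at a suitable distance $R \lesssim \log t$ changes $H$ by at most $t^{-p-1}$ in norm. Theorem~\ref{thm:set} applies to the truncated operator, and the error is controlled by Duhamel's formula and the ballistic bound.
\item The theorems bound expectations, and give information on almost every $\theta$. We obtain bounds for every $\theta$ only under a further assumption on the spectrum (Corollary~\ref{cor:porous}); in particular, we do not recover the phase-uniform logarithmic bounds of \cite{SS}. When $\mu$ has an absolutely continuous component, our bounds are of ballistic order, as they must be in view of periodic operators.
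\end{enumerate}
\end{rmk}

\section{Operators with thin spectra}\label{s:appl}

\paragraph{Transport exponents} Below, $\lim^+$ and $\lim^-$ denote the upper and the lower limit as $t \to \infty$. For $p > 0$ and $0 < q < 1$, let
\[ \beta^\pm(p) = {\lim}^\pm \frac{\log M_p(t)}{p \log t}~, \qquad D^\pm(q) = {\lim}^\pm \frac{\log \E \sum_{I \in \mathcal I_t} \mu(I)^q}{(1-q) \log t}~, \]
and set $b^\pm = \inf_{0<q<1} \left[ q + (1-q) D^\pm(q) \right]$.

\begin{cor}\label{cor:exp} Let $H$ be a stationary operator satisfying (\ref{eq:assum}). Then almost surely
\[ \beta^\pm(p) \leq b^\pm \quad (0 < p \leq 1)~, \qquad \beta^\pm(p) \leq 1 - \frac{1 - b^\pm}{p} \quad (p \geq 1)~, \]
and the same bounds hold for the exponents of $\E M_p(t)$. If the spectrum of $H$ is contained in a non-random compact set $\Sigma$, then $b^\pm \leq \dim_B^\pm \Sigma$.
\end{cor}

\begin{rmk} As soon as $D^+(q) < 1$ for a single $q \in (0,1)$, every moment is sub-ballistic by a power of $t$. For large $p$, the box-counting dimension is in general not an upper bound for the transport exponent: this fails already for the Fibonacci Hamiltonian \cite{DGY}. This is why potential theory enters Theorem~\ref{thm:set}.
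\end{rmk}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Let $b > b^+$. By (\ref{eq:muq}), $\E \max_{s \leq 2^j} M_1(s) \leq 2^{jb}$ for large $j$. The Markov inequality and the Borel--Cantelli lemma show that, almost surely, $\max_{s \leq 2^j} M_1(s) \leq j^2 2^{jb}$ for large $j$, whence $\beta^+(1) \leq b$. If $b > b^-$, we argue in the same way along a sequence $t_j \geq 2^j$ on which the right-hand side of (\ref{eq:muq}) is at most $t_j^b$. For the other moments, use $M_p \leq M_1^p$ when $p \leq 1$. When $p \geq 1$, use $M_p(t) \lesssim 1 + t^{p-1} M_1(t)$, which follows from the ballistic bound. The same inequalities apply to the expectations.

Finally, $\Sigma$ meets at most $2N(\Sigma, 1/t)$ windows, so $\sum_I \mu(I)^q \leq (2N(\Sigma, 1/t))^{1-q}$ by H\"older's inequality. Hence $D^\pm(q) \leq \dim_B^\pm \Sigma$, and we let $q \to 0$.
\end{proof}

Next, let $\dim_P \rho$ be the packing dimension of the density of states, i.e.\ the $\rho$-essential supremum of $\limsup_{\delta \to 0} \log \rho([E - \delta, E + \delta]) / \log \delta$.

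\begin{cor}\label{cor:packing} If $H$ is a stationary operator of finite range and $a > \dim_P \rho$, then $\E P_t(\|w\| > t^a) \to 0$ as $t \to \infty$.
\end{cor}

\begin{proof}
Pick $a'$ strictly between $\dim_P \rho$ and $a$, and let $B_t$ be the set of $E$ such that $\rho([E - 1/t, E + 1/t]) \geq t^{-a'}$. Then $\rho(B_t) \to 1$. A window which meets $B_t$ carries, together with its two neighbours, mass at least $t^{-a'}$, so there are at most $3t^{a'}$ such windows. By (\ref{eq:dos}),
\[ \E P_t(\|w\| > t^a) \leq C \big[ 3 R t^{a' - a} + 1 - \rho(B_t) \big] \to 0~. \qedhere \]
\end{proof}

\paragraph{Perturbations of operators with Cantor spectrum} Our assumptions are stable under perturbations which destroy any separability or reduction to one dimension.

\begin{cor}\label{cor:pert} Let $0 \leq D \leq 1$, and let $\Sigma$ be a compact set whose $\delta$-neighbourhood has measure at most $C_0 \delta^{1-D}$ for $0 < \delta \leq 2$. Let $H = H_0 + W$ be a stationary operator of range $R$, where $H_0$ is self-adjoint with spectrum in $\Sigma$ and $\|W\| \leq \epsilon \leq 1$. Then
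\[ \E M_1(t) \leq C C_0 R \left( t^D + \epsilon^{1-D} t \right)~, \quad t \geq 1~. \]
\end{cor}

\begin{proof} Theorem~\ref{thm:set}, applied to the closed $\epsilon$-neighbourhood of $\Sigma$, gives $\E M_1(t) \leq C C_0 R \, t (\epsilon + 1/t)^{1-D}$.
\end{proof}

For example, let $H_0$ act on each of the parallel planes of $\mathbb Z^3$ as the Harper operator, with magnetic flux of bounded type. Becker, Jitomirskaya, and Krasovsky \cite{BJK} cover its spectrum by $O(n)$ intervals of total length $O(1/n)$, for $n$ running over a sequence of continued fraction denominators. Consecutive denominators have bounded ratios, so one can take $D = 1/2$. We obtain $\E M_1(t) \lesssim \sqrt t + \sqrt\epsilon\, t$, uniformly in $\epsilon$, in the presence of arbitrary stationary disorder and nearest-neighbour coupling between the planes, of total norm at most $\epsilon$.

\paragraph{Bounds for all phases} A compact set $\Sigma$ is called porous if there is $\kappa > 0$ such that every interval $J$ contains an interval of length $\kappa \mes J$ disjoint from $\Sigma$. Dynamically defined Cantor sets have this property. For such spectra, one of the ingredients of Theorem~\ref{thm:set} gives a bound which requires no stationarity, and is therefore uniform in $\theta$.

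\begin{cor}\label{cor:porous} Let $\Sigma$ be porous. There exist $a < 1$ and $C, c > 0$, depending only on $\Sigma$, such that every self-adjoint operator of range $R$ with spectrum in $\Sigma$ satisfies
\[ P_t(\|w\| > L) \leq C t^2 \exp\Big( - \frac{cL}{R t^a} \Big)~, \quad t \geq 1~, \, L > 0~. \]
\end{cor}

\begin{proof}
Write $g = g_t$, and fix $E \in \mathbb R$. For $r \geq r_0 = 2/(\kappa t)$, the interval $[E-r, E+r]$ contains an interval of length $\kappa r$ disjoint from $\Sigma_t$. On its middle half, $g \geq c\, g(E + ir)$ by Harnack's inequality. By (\ref{eq:green}), $g$ is the Poisson integral of its values on $\mathbb R$, whence
\[ 2 g(E + ir) - g(E + 2ir) = \frac{6r^3}{\pi} \int \frac{g(E + x) \, dx}{(x^2 + r^2)(x^2 + 4r^2)} \geq c_1 g(E + ir) \]
with some $0 < c_1 < 1$. That is, $g(E + 2ir) \leq 2^a g(E + ir)$, where $a = \log_2(2 - c_1) < 1$. For $r \geq \diam \Sigma + 2$ we have $g(E + ir) \geq \log 4$, again by (\ref{eq:green}), since $\capa \Sigma_t \leq \frac14 \diam \Sigma_t$. Iterating from $r_0$ up to this height and using Harnack's inequality once more, we get $g(E + i/t) \geq c t^{-a}$.

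Now integrate $e^{-itz} (H - z)^{-1} \delta_0$ over the boundary of the rectangle
\[ |\Im z| \leq 1/t~, \quad \min \Sigma_t - 1/t \leq \Re z \leq \max \Sigma_t + 1/t~. \]
On this contour $|e^{-itz}| \leq e$, $\dist(z, \Sigma_t) \geq 1/t$, and $g(z) \geq c t^{-a}$ (on the vertical sides, by Harnack's inequality). It remains to apply Lemma~\ref{l:ct} below.
\end{proof}

\section{Optimality}\label{s:opt}

All the examples in this section are constructed on $\mathbb Z$. They are transferred to $\mathbb Z^\nu$ by letting the same operator act on every line parallel to the first axis; this preserves ergodicity, the spectrum, and the moments. We write $G_z = (H - z)^{-1}$. With $\eta = 1/t$, the Plancherel theorem and stationarity give
\begin{equation}\label{eq:planch}
\E \langle P(w) \rangle_t = \frac{\eta}{\pi} \int_{\mathbb R} \E |G_{E + i\eta}(w, 0)|^2 \, dE = \frac{\eta}{\pi} \int_{\mathbb R} \E |G_{E + i\eta}(0, -w)|^2 \, dE~.
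\end{equation}

\paragraph{Finite-gap operators} For a Jacobi matrix $H$ on $\mathbb Z$, let $a = H(0,1)$. Let $G_z^-$ and $G_z^+$ be the resolvents of the restrictions of $H$ to $(-\infty, 0]$ and $[1, \infty)$, and set $m_-(z) = G_z^-(0,0)$, $m_+(z) = G_z^+(1,1)$.

We use the following classical facts (see \cite{SY} and \cite[Chapters 8--9]{Tes}). For any finite union $K$ of non-degenerate compact intervals, there exists an ergodic (quasiperiodic) family of Jacobi matrices with spectrum $K$ whose density of states is the equilibrium measure of $K$, and which is reflectionless. The last property means that the function $\mathfrak m(z)$, equal to $a^2 m_+(z)$ for $\Im z > 0$ and to $1/m_-(z)$ for $\Im z < 0$, extends analytically across the interior of $K$.

\begin{proof}[Proof of the second item of Theorem~\ref{thm:set}]
Take this family for $K = \Sigma_t$, and let $z = E + i\eta$ with $E \in K$ and $\eta = 1/t$. For $x \leq 0 < y$, the resolvent identity gives
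\[ G_z(x,y) = - \frac{a \, G_z^-(x, 0) \, G_z^+(1, y)}{1 - a^2 m_+(z) m_-(z)}~. \]
Since $\sum_x |G_z^-(x,0)|^2 = \Im m_-(z)/\eta$, and similarly for $G_z^+$,
\begin{equation}\label{eq:transp}
\eta^2 \sum_{x \leq 0 < y} |G_z(x,y)|^2 = \frac{a^2 \, \Im m_+(z) \, \Im m_-(z)}{|1 - a^2 m_+(z) m_-(z)|^2} = \frac{\Im \mathfrak m(z) \, \Im \mathfrak m(\bar z)}{|\mathfrak m(z) - \overline{\mathfrak m(\bar z)}|^2} = \frac{1}{4 \cosh^2(d/2)}~,
\end{equation}
where $d$ is the hyperbolic distance between $\mathfrak m(z)$ and $\mathfrak m(\bar z)$ in the upper half-plane.

The point $E$ lies in an interval $J \subset K$ of length $2\eta$. The function $\mathfrak m$ maps the domain $(\mathbb C \setminus \mathbb R) \cup \operatorname{int} J$ into the upper half-plane. By scaling, the hyperbolic distance between $z$ and $\bar z$ in this domain is bounded by an absolute constant. Thus $d \leq C$ by the Schwarz--Pick lemma, and taking expectations in (\ref{eq:transp}) we find that
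\[ \sum_w |w| \, \E |G_z(0,w)|^2 \geq c \eta^{-2}~. \]
On the other hand, by the inequality $s/(1+s) \leq \log(1+s)$ and (\ref{eq:gamma}),
\[ \sum_w \E |G_z(0,w)|^2 = \int \frac{d\omega_t(x)}{|x - z|^2} \leq 2 \eta^{-2} \gamma_t(E)~. \]
H\"older's inequality now yields $\sum_w |w|^p \, \E |G_z(0,w)|^2 \geq c_p \eta^{-2} \gamma_t(E)^{1-p}$. Integrate over $E \in K$ and use (\ref{eq:planch}).
\end{proof}

\paragraph{Operators with prescribed spectrum} The operator just considered depends on $t$. For the first moment, a single operator with spectrum exactly $\Sigma$ works for all large times, at the cost of a logarithmic factor.

\begin{prop}\label{prop:exact} For every infinite compact $\Sigma \subset \mathbb R$, there exists an ergodic operator of range $1$ with spectrum $\Sigma$ such that $\E \langle M_1 \rangle_t \geq c N(\Sigma, 1/t) / \log^2 t$ for all sufficiently large $t$.
\end{prop}

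\begin{proof}
Let $E_1, \dots, E_n$, $n \geq 2$, be real numbers at distance at least $1/t$ from one another. There exists an $n \times n$ Jacobi matrix $J$ with these eigenvalues which commutes with the reflection $x \mapsto n + 1 - x$ (see \cite{dBG}). Its normalised eigenvectors $\psi_j$ are even or odd. If $X$ is the operator of multiplication by $x - (n+1)/2$, we thus have $\langle \psi_j, X \psi_j \rangle = 0$. Further,
\[ \sum_{x,y} (x-y)^2 |e^{isJ}(x,y)|^2 = \| [X, e^{isJ}] \|_{\HS}^2 = \sum_{j \neq l} |\langle \psi_j, X \psi_l \rangle|^2 \, |e^{isE_j} - e^{isE_l}|^2~. \]
The time average of the last factor is $2 - 8/(4 + t^2 (E_j - E_l)^2) \geq 2/5$, and $\|X\|_{\HS}^2 = n(n^2-1)/12$. As $|x - y| \leq n$, it follows that
\begin{equation}\label{eq:block}
\Big\langle \frac1n \sum_{x,y} |x - y| \, |e^{isJ}(x,y)|^2 \Big\rangle_t \geq \frac{n^2 - 1}{30 n} \geq \frac{n}{40}~.
\end{equation}

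For $k \geq 1$, choose a maximal $2^{-k}$-separated subset of $\Sigma$. Let $n_k$ be its cardinality and $J_k$ the corresponding matrix. Let $H$ be the stationary version of a direct sum of independent consecutive blocks, where $J_k$ is chosen with probability proportional to $1/(k^2 n_k)$. The mean length of a block is finite, so this stationary renewal process exists and is ergodic. Every block occurs almost surely, hence the spectrum is $\Sigma$.

With probability $c/k^2$, the origin lies in a block $J_k$, and its position within the block is uniform. For $2^k \leq t < 2^{k+1}$ with $k$ large, (\ref{eq:block}) gives $\E \langle M_1 \rangle_t \geq c n_k / k^2$, while $N(\Sigma, 1/t) \leq 4 n_k$ by maximality.
\end{proof}

\begin{rmk} The other two theorems are also sharp.
\begin{enumerate}
\item Given $0 < q < b < 1$, let the blocks be free Laplacians on intervals, and let the block containing the origin have length $\ell$ with probability proportional to $\ell^{b-2}$. For $t \geq 1$ the measure $\mu$ charges at most $C \min(\ell, t)$ windows, hence
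\[ t^q \, \E \sum_I \mu(I)^q \lesssim t^q \, \E \min(\ell, t)^{1-q} \lesssim t^b~. \]
With probability $\gtrsim t^{b-1}$, the origin is at distance at least $Ct$ from both ends of its block, and then $M_1(t) \gtrsim t$ for large $t$. Both sides of (\ref{eq:muq}) are therefore of order $t^b$. Here the spectrum is $[-2,2]$, so Theorem~\ref{thm:mu} is not a consequence of Theorem~\ref{thm:set}.
\item For the Harper operator on $\mathbb Z^2$ with flux of Roth type, Bellissard, Guarneri, and Schulz-Baldes \cite{BGS} proved that the time-averaged transport exponent of order $p \in (0,1)$ is at least the generalised dimension of $\rho$ of order $1-p$. The exponent provided by Theorem~\ref{thm:dos} thus cannot be lowered in general.
\end{enumerate}
\end{rmk}

\section{Proof of the main theorems}\label{s:proof}

For $B \subset \mathbb Z^\nu$, let $\chi_B$ be the projection onto $\ell_2(B)$. We pass from boxes to moments by a counting argument. Let $\Lambda_n = [1,n]^\nu$, and let $\Lambda_n^L$ be the set of sites at distance at most $L \geq 0$ from $\Lambda_n$. Considering the largest coordinate of $w$, we see that
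\begin{equation}\label{eq:count}
\# \{ x \in \Lambda_n : x + w \notin \Lambda_n^L \} \geq n^{\nu-1} \min\big( (\|w\| - L)_+, n \big)~.
\end{equation}

\paragraph{The flux through the boundary} The following main lemma is deterministic. We denote by $\mu_y$ the spectral measure of $H$ at $\delta_y$.

\begin{lemma}\label{l:main} Let $H$ be a bounded self-adjoint operator satisfying (\ref{eq:assum}), and let $\Lambda \subset \mathbb Z^\nu$ be finite. Let $b(y) = \sum_{y'} |H(y,y')|$, where the sum is over $y' \notin \Lambda$ if $y \in \Lambda$, and over $y' \in \Lambda$ if $y \notin \Lambda$. Then
\begin{equation}\label{eq:main}
\sum_{x \in \Lambda} \max_{0 \leq s \leq t} \sum_{y \notin \Lambda} |e^{isH}(x,y)|^2 \leq 12 \sum_{y \in \mathbb Z^\nu} \sum_{I \in \mathcal I_t} \log\big( 1 + b(y) t \mu_y(I) \big)~.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi = 1 - \chi_\Lambda$. For any vector $v$, we have $|\langle v, [H, \chi] v \rangle| \leq \sum_y b(y) |v(y)|^2$. Differentiating $\|\chi e^{-isH} v\|^2$ in $s$, we obtain for $0 \leq s \leq t$
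\[ \| \chi e^{-isH} v \|^2 \leq \|\chi v\|^2 + Q(v)~, \qquad Q(v) = \int_0^t \sum_y b(y) \, |\langle e^{is'H} \delta_y, v \rangle|^2 \, ds'~. \]
Let $\Pi$ be an orthogonal projection of finite rank. For $x \in \Lambda$, decompose $\delta_x = u + v$ with $u = \Pi \delta_x$. Since $\chi \delta_x = 0$, we have $\|\chi v\| = \|\chi u\| \leq \|u\|$, and therefore
\[ \| \chi e^{-isH} \delta_x \|^2 \leq 2\|u\|^2 + 2 \|\chi e^{-isH} v\|^2 \leq 4 \|\Pi \delta_x\|^2 + 2 Q\big((1 - \Pi) \delta_x\big)~. \]
The right-hand side does not depend on $s$. Summing over $x$, we bound the left-hand side of (\ref{eq:main}) by
\begin{equation}\label{eq:Pi}
4 \rank \Pi + 2 \int_0^t \sum_y b(y) \, \| (1 - \Pi) e^{isH} \delta_y \|^2 \, ds~.
\end{equation}

It remains to choose $\Pi$. Set $\sigma_{y,I} = b(y) t \mu_y(I)$. Let $r_{y,I} = 0$ if $\sigma_{y,I} \leq 1$, and $r_{y,I} = \lceil \log_4 \sigma_{y,I} \rceil$ otherwise. As $\sum_{y,I} \sigma_{y,I} < \infty$, only finitely many $r_{y,I}$ are non-zero. Let $\Pi$ project onto the span of the vectors
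\[ H^j \mathbf 1_I(H) \delta_y~, \quad y \in \mathbb Z^\nu~, \, I \in \mathcal I_t~, \, 0 \leq j < r_{y,I}~. \]
For $0 \leq s \leq t$, the first $r$ terms of the Taylor series of $E \mapsto e^{isE}$ about the centre of $I$ approximate this function on $I$ to within $2^{-r}$. By the spectral theorem,
\[ \| (1 - \Pi) e^{isH} \delta_y \|^2 \leq \sum_I 4^{-r_{y,I}} \mu_y(I)~. \]
Hence (\ref{eq:Pi}) is at most $4 \sum_{y,I} ( r_{y,I} + 4^{-r_{y,I}} \sigma_{y,I} )$. A term with $\sigma = \sigma_{y,I} \leq 1$ equals $\sigma$, and a term with $\sigma > 1$ is at most $2 + \log_4 \sigma$. In both cases it does not exceed $3 \log(1 + \sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mu}]
Take expectations in (\ref{eq:main}) with $\Lambda = \Lambda_n$. By stationarity and (\ref{eq:count}) with $L = 0$, the left-hand side becomes
\[ \E \sum_{x \in \Lambda_n} \max_{s \leq t} \sum_{w : \, x + w \notin \Lambda_n} P_s(w) \geq n^{\nu-1} \, \E \max_{s \leq t} \sum_w P_s(w) \min(\|w\|, n)~. \]
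For $k \geq 1$, at most $4\nu (n + 2k)^{\nu-1}$ sites $y$ are at distance exactly $k$ from whichever of the two sets $\Lambda_n$, $\mathbb Z^\nu \setminus \Lambda_n$ does not contain them. For these sites $b(y) \leq h_k$. Each $\mu_y$ is distributed as $\mu$, so the expectation of the right-hand side of (\ref{eq:main}) is at most
\[ 48 \nu \sum_{k \geq 1} (n + 2k)^{\nu-1} \, \E \sum_I \log\big(1 + h_k t \mu(I)\big)~. \]
Divide by $n^{\nu-1}$ and let $n \to \infty$. On the left we use monotone convergence. On the right we use dominated convergence, the inner sum being at most $h_k t$. This proves (\ref{eq:mu}), and (\ref{eq:muq}) follows from $\log(1 + \sigma) \leq \sigma^q / q$.
\end{proof}

\paragraph{The rank of the resolvent across the boundary} From now on, $H$ has range $R$. For non-real $z$, the identity $\chi_\Lambda (H - z) G_z (1 - \chi_\Lambda) = 0$ gives
\[ \chi_\Lambda G_z (1 - \chi_\Lambda) = - (H_\Lambda - z)^{-1} \, \chi_\Lambda H (1 - \chi_\Lambda) \, G_z (1 - \chi_\Lambda)~, \]
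where $H_\Lambda$ is the restriction of $H$ to $\Lambda$. For $\Lambda = \Lambda_n$, the matrix $\chi_\Lambda H (1 - \chi_\Lambda)$ has at most $2\nu R n^{\nu-1}$ non-zero rows, whence
\begin{equation}\label{eq:rank}
\rank \chi_{\Lambda_n} G_z (1 - \chi_{\Lambda_n}) \leq 2 \nu R n^{\nu-1}~.
\end{equation}
This turns bounds on the operator norm into bounds on the Hilbert--Schmidt norm. For instance, applying (\ref{eq:rank}) to $z$ and to $\bar z$, we get
\begin{equation}\label{eq:comm}
\| [G_z, \chi_{\Lambda_n}] \|_{\HS}^2 \leq 4 \nu R n^{\nu-1} |\Im z|^{-2}~.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:dos}]
Let $\eta = 1/t$. Let $B$ be the union of the windows with $\rho(I) \geq R/L$, and let $m$ be their number. If $m = 0$, the first sum in (\ref{eq:dos}) equals $1$, and the first estimate is trivial. Otherwise, set
\[ f(E) = e^{itE} \big(1 - t \dist(E, B)\big)_+~. \]
We claim that for all real $E, E'$
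\begin{equation}\label{eq:dom}
|f(E) - f(E')|^2 \leq C \eta \int_B \Big| \frac{1}{E - x - i\eta} - \frac{1}{E' - x - i\eta} \Big|^2 dx~.
\end{equation}
We may assume that $f(E) \neq 0$, so that $E$ is within $\eta$ of a window $I \subset B$. Let $\Delta = |E - E'|$. For $x \in I$, the difference under the integral has modulus at least
\[ \frac{\Delta}{3\eta (\Delta + 3\eta)} \geq \frac{\min(1, t\Delta)}{12 \eta}~, \]
whereas $|f(E) - f(E')| \leq 2 \min(1, t\Delta)$. This proves (\ref{eq:dom}).

Left and right multiplication by $H$ are commuting self-adjoint operators on the space of Hilbert--Schmidt operators. If $\lambda$ is their joint spectral measure at $\chi_{\Lambda_n}$, then
\[ \| [F(H), \chi_{\Lambda_n}] \|_{\HS}^2 = \iint |F(E) - F(E')|^2 \, d\lambda(E, E') \]
for every bounded Borel function $F$. Integrating (\ref{eq:dom}) against $\lambda$ and using (\ref{eq:comm}), we obtain $\| [f(H), \chi_{\Lambda_n}] \|_{\HS}^2 \leq C R m n^{\nu-1}$. By stationarity and (\ref{eq:count}), letting $n \to \infty$,
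\[ \sum_w \|w\| \, \E |f(H)(0,w)|^2 \leq C R m~. \]
On the other hand,
\[ \sum_w \E \big| (e^{itH} - f(H))(0,w) \big|^2 = \int |e^{itE} - f(E)|^2 d\rho(E) \leq \rho(\mathbb R \setminus B)~. \]
Thus $\E P_t(\|w\| > L) \leq 2 C R m / L + 2 \rho(\mathbb R \setminus B)$, which is the first estimate in (\ref{eq:dos}). For the second one, integrate the first against $p L^{p-1} dL$, and note that
\[ \int_0^\infty p L^{p-1} \min\big(\rho(I), R/L\big) \, dL = \frac{R^p \rho(I)^{1-p}}{1-p}~. \qedhere \]
\end{proof}

\paragraph{A Combes--Thomas estimate adapted to the spectrum} For the higher moments we also need the decay of the resolvent. That the exponential rate is at least $g_t(z)/R$ is a classical consequence of polynomial approximation (cf.\ \cite{DMS}). The point of the next lemma is that the prefactor is uniform in $\Sigma$ and $t$. The use of the Poisson measure together with a weak type estimate is borrowed from \cite[Lemma 4.1]{SS}.

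\begin{lemma}\label{l:ct} Let $H$ be a self-adjoint operator of range $R$ with spectrum in $\Sigma_t$. If $B, B' \subset \mathbb Z^\nu$ are at distance greater than $L \geq 0$ and $\dist(z, \Sigma_t) \geq 1/t$, then
\[ \| \chi_B G_z \chi_{B'} \| \leq C t \, e^{-L g_t(z)/R}~, \]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Write $K = \Sigma_t$, $g = g_t$, $\eta = 1/t$, and $d(z) = \dist(z, K)$. For unit vectors $\varphi \in \ell_2(B)$ and $\psi \in \ell_2(B')$, the function $F(z) = \langle \varphi, G_z \psi \rangle$ is the Cauchy transform of a complex measure on $K$ of total variation at most $1$. We may assume that $F \not\equiv 0$.

Let $l = \lfloor L/R \rfloor + 1$. Then $\langle \varphi, H^j \psi \rangle = 0$ for $0 \leq j < l$, so $F(z) = O(|z|^{-l-1})$ at infinity. The function
\[ u = \log |\eta F| + l g \]
is subharmonic in $\mathbb C \setminus K$ and tends to $-\infty$ at infinity. It suffices to bound
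\[ u^* = \sup_{z \notin K} \Big[ u(z) - \log_+ \frac{\eta}{d(z)} \Big] \]
by an absolute constant. By the maximum principle in $\{d > \eta\}$, the supremum may be restricted to $0 < d(z) \leq \eta$. It is then finite, since $|F(z)| \leq 1/d(z)$. Assume that $u^* > 0$, and fix $z$ with $r = d(z) \in (0, \eta]$.

The value $u(z)$ is at most the average of $u$ over the disc of radius $r/2$ about $z$. In each of the two half-planes, $F$ is a linear combination of Herglotz functions and so lies in the Smirnov class. Hence $\log|F|$ is at most the Poisson integral of its boundary values (see \cite{Gar}), while $g$ is equal to its Poisson integral. Therefore
\begin{equation}\label{eq:poisson}
u(z) \leq \sum_\pm \int_{\mathbb R} u(x \pm i0) \, k_\pm(x) \, dx~, \qquad k_\pm(x) = \frac{4}{\pi r^2} \int_{|\zeta - z| < r/2, \, \pm \Im \zeta > 0} \frac{|\Im \zeta|}{\pi |x - \zeta|^2} \, d^2\zeta~.
\end{equation}
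The sum $k = k_+ + k_-$ is a probability density. Since $|\Im z| \leq r$, we have
\begin{equation}\label{eq:k}
k(x) \leq \frac{C r}{r^2 + |x - z|^2} \quad (x \in \mathbb R)~, \qquad k(x) \geq \frac cr \quad (|x - z| \leq 2r)~.
\end{equation}
The components of $K$ are longer than $r$, so $K$ contains an interval of length $r$ within distance $2r$ of $z$. Thus $\int_K k \geq c$.

Now we estimate the boundary values. Since $g = 0$ on $K$, and by the definition of $u^*$,
\[ u(x \pm i0) - \log \frac\eta r \leq \begin{cases} \log_+ |r F(x \pm i0)|~, & x \in K~, \\ u^* + \log_+ (r / d(x))~, & x \notin K~. \end{cases} \]
By Kolmogorov's weak type inequality, $\mes\{ x : |F(x \pm i0)| > s \} \leq C/s$. Hence $\int \log_+ |rF(x \pm i0)| \, dx \leq Cr$, and by (\ref{eq:k}) the contribution of this term to (\ref{eq:poisson}) is at most $C$.

Next, for real $x \notin K$ we have $\log_+(r/d(x)) \leq \sum_{\xi} \log_+ (r/|x - \xi|)$, where $\xi$ runs over the endpoints of the components of $K$. The left endpoints are $r$-separated, and so are the right ones. By (\ref{eq:k}),
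\[ \int_{\mathbb R \setminus K} \log_+ \frac{r}{d(x)} \, k(x) \, dx \leq C \sum_\xi \frac{r^2}{r^2 + |\xi - z|^2} \leq C~. \]
Altogether, $u(z) - \log(\eta/r) \leq (1 - c) u^* + C$. Taking the supremum over $z$, we conclude that $u^* \leq C/c$.
\end{proof}

\paragraph{Removing the time average} The last ingredient is a triangle inequality for the dynamics. The proof follows the usual argument showing that the bounded functions in a Sobolev space form an algebra.

\begin{lemma}\label{l:avg} If $H$ is stationary, then $\E M_p(t) \leq C 4^p \, \E \langle M_p \rangle_t$ for all $p, t > 0$.
\end{lemma}

\begin{proof}
Consider the algebra of uniformly bounded random operators $X$ which satisfy (\ref{eq:cov}) with the same phases as $H$, and set
\[ \|X\|_2^2 = \E \sum_w |X(0,w)|^2 = \E \sum_w |X(w,0)|^2~. \]
The two expressions agree by stationarity. They show, respectively, that $\|XY\|_2 \leq \|X\|_2 \sup_\theta \|Y\|$ and $\|XY\|_2 \leq \|Y\|_2 \sup_\theta \|X\|$.

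Fix a smooth $\Phi : \mathbb R^\nu \to [0,1]$ with $\Phi(x) = 1$ for $\|x\| \leq 1$ and $\Phi(x) = 0$ for $\|x\| \geq 2$. Given $L > 0$, let $X'(x,y) = \Phi((x-y)/L) X(x,y)$. The Fourier inversion formula for $\Phi$ represents $X'$ as an absolutely convergent integral of conjugates of $X$ by diagonal unitaries. Hence $\|X'\| \leq C\|X\|$, and $X'$ belongs to the same algebra.

For $0 \leq s \leq t$, let $U = e^{isH}$ and $V = e^{i(t-s)H}$. The entries $(U'V')(0,w)$ vanish for $\|w\| > 4L$, and $e^{itH} - U'V' = (U - U')V + U'(V - V')$. Therefore
\[ \E P_t(\|w\| > 4L) \leq \|e^{itH} - U'V'\|_2^2 \leq C \big[ \E P_s(\|w\| > L) + \E P_{t-s}(\|w\| > L) \big]~. \]
Averaging over $s \in [0,t]$, we get $\E P_t(\|w\| > 4L) \leq C \, \E \langle P(\|w\| > L) \rangle_t$. It remains to integrate against $p L^{p-1} dL$.
\end{proof}

\begin{proof}[Proof of the first item of Theorem~\ref{thm:set}]
By Lemma~\ref{l:avg}, it is enough to bound $\E \langle M_p \rangle_t$. We keep the notation $K, g, \eta, d$ from the proof of Lemma~\ref{l:ct}, and write $\gamma = \gamma_t$.

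Let $z = E + i\eta$ and $L \geq 0$. The rank of $\chi_{\Lambda_n} G_z (1 - \chi_{\Lambda_n^L})$ is bounded by (\ref{eq:rank}). Its norm is bounded by Lemma~\ref{l:ct}, and also by $1/d(E)$. The square of its Hilbert--Schmidt norm is at most the rank times the square of the norm. Taking expectations, using (\ref{eq:count}), and letting $n \to \infty$, we obtain
\begin{equation}\label{eq:fixedE}
\sum_w (\|w\| - L)_+ \, \E |G_z(0,w)|^2 \leq C R \min\Big( \eta^{-2} e^{-2L\gamma(E)/R}, \, d(E)^{-2} \Big)~.
\end{equation}
According to (\ref{eq:planch}), we have to integrate (\ref{eq:fixedE}) against $\eta \, dE$. The integral over $K$ is at most $C R t \int_K e^{-2L\gamma(E)/R} dE$. Let us show that the gaps contribute a term of the same form.

Let $E \notin K$, and let $\xi$ be the endpoint of $K$ closest to $E$; say, $\xi < E$. We claim that $\gamma(E) \geq c \gamma(\xi)$. If $E - \xi \leq \eta$, this is Harnack's inequality. Otherwise, the interval $(\xi, 2E - \xi)$ is disjoint from $K$, and by (\ref{eq:green}) the function $g$ is concave and positive on it. Thus
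\[ \gamma(E) \geq g(E) \geq \tfrac12 \, g(\xi + \eta) \geq c \gamma(\xi)~, \]
where the last step is again Harnack's inequality, since $d(\xi + \eta) = \eta$.

As $\int_0^\infty \min(a^2, s^{-2}) \, ds = 2a$, the energies $E \notin K$ closest to a given endpoint $\xi$ contribute at most $C R e^{-cL\gamma(\xi)/R}$. Let $J_\xi \subset K$ be the interval of length $\eta$ adjacent to $\xi$. On $J_\xi$ we have $\gamma \leq C\gamma(\xi)$, so this contribution is at most $C R t \int_{J_\xi} e^{-cL\gamma(E)/R} dE$, with a smaller $c$. The intervals $J_\xi$ have disjoint interiors, because the components of $K$ have length at least $2\eta$. We have proved that
\begin{equation}\label{eq:final}
\sum_w (\|w\| - L)_+ \, \E \langle P(w) \rangle_t \leq C R t \int_{\Sigma_t} e^{-cL\gamma_t(E)/R} \, dE~, \quad L \geq 0~.
\end{equation}
For $p = 1$, take $L = 0$. For $p > 1$, integrate (\ref{eq:final}) against $p(p-1) L^{p-2} dL$. The left-hand side becomes $\E \langle M_p \rangle_t$, and the right-hand side becomes $C \, \Gamma(p+1) \, c^{1-p} R^p S_p(\Sigma, t)$.
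\end{proof}

\end{document}
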